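# Non-uniqueness of smooth solutions at the hyperbolicity threshold for the two-layer shallow water equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ initial data for the one-dimensional two-layer shallow water equations, strictly hyperbolic except at one point, which admit a continuum of $C^\infty$ solutions. All of these solutions are strictly hyperbolic for positive times. The result holds for every density ratio, and for a general class of systems of conservation laws. In particular, Holmgren's uniqueness theorem does not extend to analytic quasilinear systems in two independent variables.

## 1. Introduction

Let $0<\mu<1$, and consider the two-layer shallow water equations
$$
\left\{\begin{aligned}
&\partial_th_i+\partial_x(h_iv_i)=0,\qquad i=1,2,\\
&\partial_tv_1+\partial_x\big(\tfrac12v_1^2+h_1+h_2\big)=0,\\
&\partial_tv_2+\partial_x\big(\tfrac12v_2^2+\mu h_1+h_2\big)=0,
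\end{aligned}\right.\tag{1.1}
$$
for $t\ge0$ and $x\in\mathbb R$. Here $h_i>0$ and $v_i$ are the depths and velocities of the upper ($i=1$) and lower ($i=2$) layers, $\mu$ is the ratio of their densities, and gravity has been normalized. This is the basic model for long waves in a stratified fluid with a free surface and a flat bottom; see [1, 15].

The system changes type. For small shear $|v_1-v_2|$ it has four distinct real characteristic speeds, two fast surface speeds and two slow internal ones. At a critical shear the internal speeds meet, and just beyond it they are complex. We ask whether a smooth solution is still determined by its data when the data touch this threshold. The relevant earlier results fall into two groups.

(i) In the strictly hyperbolic region, smooth solutions of (1.1) exist locally and are unique [1, 12]. For general quasilinear systems, Métivier [11] proved that complex characteristics destroy Hölder dependence on the data. Lerner, Nguyen and Texier [8] extended this to solutions which cross the threshold; see also [13, 14]. These results compare solutions with different data, and do not decide whether one datum can have two smooth solutions. The non-uniqueness theorems for one-dimensional conservation laws in [2, 7] concern continuous or bounded weak solutions.

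(ii) For linear analytic systems, Holmgren's theorem gives uniqueness with no hyperbolicity assumption. Uniqueness of smooth solutions persists for scalar analytic nonlinear equations of first order [9], but Métivier [10] showed that it can fail for nonlinear systems. His examples are built from linear counterexamples by adjoining a transport equation in an extra variable, and so have at least three independent variables. In two variables, Colombini, Jannelli and Spagnolo [4] found a linear weakly hyperbolic counterexample, with specially chosen non-analytic coefficients. We know of no earlier counterexample for an analytic system in two independent variables.

Our main result answers the question in the negative. The flux in (1.1) is a quadratic polynomial, and there is no force or variable coefficient at our disposal.

**Theorem 1** (Non-uniqueness for two-layer flow). *Let $0<\mu<1$, $V=(1-\sqrt\mu)^{1/2}$, and $U_*=(h_1,h_2,v_1,v_2)=(1,1,V,-V)$. For every $m\in\mathbb N$ and $\epsilon>0$ there is $U_0\in C^\infty(\mathbb R)$, with $U_0(0)=U_*$ and $\|U_0-U_*\|_{C^m}<\epsilon$, for which the following holds.*

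*For some $T_*>0$, system (1.1) has a continuum of solutions in $C^\infty([0,T_*]\times\mathbb R)$ with initial value $U_0$. Each takes values in the strictly hyperbolic region at every $(t,x)\ne(0,0)$. They all agree outside a cone $|x|\le\bar ct$, and no two agree in a neighborhood of the origin.*

We deduce this from a result on general systems
$$
\partial_tU+\partial_xf(U)=0,\qquad U\in\mathbb R^d,\tag{1.2}
$$
with $f$ smooth near a state $U_*$. Our first assumption is:

**(A1)** The eigenvalues of $Df(U_*)$ are real. One is double, with a one-dimensional eigenspace, and the others are simple. The double eigenvalue is neither the largest nor the smallest.

For $U$ near $U_*$, the double eigenvalue splits as $b(U)\pm\sqrt{\alpha(U)}$, with $b,\alpha$ smooth and $\alpha(U_*)=0$. Strict hyperbolicity means $\alpha>0$. Our second assumption is:

**(A2)** The differential $d\alpha(U_*)$ does not vanish on the eigenvectors of the double, the largest, or the smallest eigenvalue.

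**Theorem 2.** *The conclusions of Theorem 1 hold for every system (1.2) and state $U_*$ satisfying (A1) and (A2).*

The proof uses the fast waves as a source of variable coefficients. Two incoming fast waves keep $\alpha$ positive, and one of them carries a sequence of short bursts of oscillation, which we call *pumps*. The pumps reach $x=0$ at times $t_k\downarrow0$. The $k$th pump amplifies slow waves of a frequency $\lambda_k$ by parametric resonance. The amplified packet is much narrower than $\lambda_{k-1}^{-1}$, so its quadratic self-interaction acts as a point source at the next, lower, frequency. The strength of this source is the integral of a square, which rules out cancellation. A disturbance can therefore come in from infinite frequency at $t=0$.

Several ingredients have precedents. Resonance near a degeneracy is the mechanism of the linear examples [4, 5], and our square-wave pump is a smoothed form of Meissner's equation. Corrected energies like that of Lemma 6 appear in [16]. Quadratic transfer from each frequency to the next lower one is used for Navier–Stokes in [3]. Obtaining a second solution as a limit of solutions started at times tending to zero follows [17]. The work here is to produce the pumps within an exact solution, and to control every stage of the cascade in $C^\infty$.

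**Remark 1.** If $U_0$ is strictly hyperbolic at the origin as well, uniqueness near the origin is classical. Thus the degenerate set in Theorem 1 is as small as possible. Since our solutions are smooth, they satisfy every entropy balance with equality, and no entropy condition distinguishes them.

**Remark 2.** As plane waves, these solutions also give non-uniqueness for the two-layer equations in two horizontal dimensions.

**Remark 3.** Assumption (A1) requires $d\ge4$, so we do not treat the $2\times2$ rigid-lid model. Nor do we address Gevrey data.

### Outline of the paper

Section 2 describes a background solution, states an iterative proposition for its perturbations, and derives Theorem 2. Section 3 proves the iterative proposition. Appendix A verifies (A1) and (A2) for (1.1), Appendix B constructs the background, and Appendix C collects the relations between parameters.

## 2. Notation and Preliminaries

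Constants $C$ and $C_m$ may change from line to line. They never depend on the indices $k,K$ or on the sequence $(n_k)$ introduced below. For small $t$, a factor $t^{-C}$ also absorbs multiplicative constants. We write $\nabla=(\partial_t,\partial_x)$, $q_-=\max(-q,0)$, and $\delta_0$ for the Dirac mass at $x=0$.

We use the classical local theory of strictly hyperbolic systems in one dimension (see [6, Chapter IV]). On a domain of determinacy, smooth data with values in the strictly hyperbolic region have a unique local smooth solution. It has finite speed of propagation and depends continuously on the data. It continues as long as its first derivatives stay bounded and its values stay in a compact subset of that region.

Put $A=Df$. After a translation, a Galilean transformation and a linear change of unknowns, we have $U_*=0$, $f(0)=0$, and
$$
A_0:=A(0)=\operatorname{diag}\left(\begin{pmatrix}0&1\\0&0\end{pmatrix},c_3,\dots,c_d\right),
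$$
where $c_3>0$ is the largest eigenvalue and $c_4<0$ the smallest. We modify $f$ away from $0$ so that it is defined on $\mathbb R^d$.

For matrices $B$ near $A_0$ there is a smooth $P(B)$, with $P(A_0)=I$, such that
$$
P^{-1}BP=D:=\operatorname{diag}\left(\begin{pmatrix}b&1\\ \alpha&b\end{pmatrix},c_3(B),\dots,c_d(B)\right).\tag{2.1}
$$
Indeed, let $\Pi$ be the spectral projection for the two eigenvalues near $0$, and let $b$ be their mean. Take $(B-b)\Pi e_2$ and $\Pi e_2$ as the first two columns of $P$, and apply the Cayley–Hamilton theorem.

The $(2,1)$ entry of any commutator with $A_0$ vanishes. Hence $\alpha(U)=A_{21}(U)+O(|U|^2)$. By (A2), we may rescale the pair $(e_1,e_2)$ and the vectors $e_3,e_4$ so that
$$
\partial_1^2f_2(0)=\partial_1\alpha(0)=2,\qquad\partial_3\alpha(0)=\partial_4\alpha(0)=1.\tag{2.2}
$$

Let $\bar c=2\max|c_j|$. All the characteristic speeds that occur will be at most $2\bar c/3$ in absolute value. Set
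$$
\rho=t+|x|/\bar c,\qquad r_+=t-x/c_3,\qquad r_-=t-x/c_4.
$$
For $t\ge0$ we have $\rho\le\max(r_+,r_-)\le C\rho$. We always work where $\rho$ is small, and *the cone* means $\{|x|\le\bar ct\}$.

### 2.1. The background solution

Let $a(r)=\exp(-\log^2r)$ for small $r>0$, and $a(r)=0$ for $r\le0$. Then $a(r^q)=a(r)^{q^2}$, while multiplying $r$ by a constant changes $a(r)$ by at most a factor $r^{-C}$. Define
$$
t_k=2^{-20^k},\qquad a_k=a(t_k),\qquad\theta_k=t_k^2,
$$
so that $a_{k+1}=a_k^{400}$.

Let $0\le n_k\le t_k^{-1/4}$ be integers. We define a smooth function $p\ge0$ on $(0,\infty)$, supported in the intervals
$$
[t_k+3j\theta_k,\ t_k+(3j+1)\theta_k],\qquad0\le j<n_k.
$$
On each interval, $p$ rises monotonically from $0$ to $\log4$ over the first $\theta_k^2$, stays constant, and falls monotonically to $0$ over the last $\theta_k^2$. We can arrange $|p^{(j)}(r)|\le C_jr^{-4j}$. The $k$th pump has $n_k$ periods of length $3\theta_k$, and lies in $[t_k,2t_k]$. Set
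$$
F=ae^p,\qquad G(r)=a(r/2),
$$
$$
U^1=F(r_+)e_3+G(r_-)e_4,\qquad\gamma=F(r_+)+G(r_-).
$$
Then $\partial_tU^1+A_0\partial_xU^1=0$, and
$$
a(\rho/2)\le\gamma\le\rho^{-C}a(\rho),\qquad|\nabla\gamma|\le\rho^{-C}\gamma.\tag{2.3}
$$

We write $g\in S^\nu$ if $|\nabla^jg|\le\rho^{-C_j}a(\rho)^\nu$ for every $j$, and we put $S^\infty=\bigcap_\nu S^\nu$. Thus $U^1\in S^1$. Elements of $S^\nu$ with $\nu>0$ are smooth and vanish to infinite order at the origin.

**Proposition 3** (Background). *There are $T_0>0$ and a nondecreasing sequence $\nu_k\to\infty$, with $\nu_k\le k$, for which the following holds. If $n_k\le\nu_k|\log a_k|$ for all $k$, then (1.2) has a smooth solution $u$ on*
$$
\Omega=\{0\le t\le T_0/2,\ \rho\le T_0\}
$$
*with $u(0,\cdot)=U^1(0,\cdot)$ and $u-U^1\in S^2$. The bounds are uniform in $(n_k)$.*

This is proved in Appendix B. By (2.2), both $\alpha(u)-\gamma$ and $A_{21}(u)-\gamma$ belong to $S^2$. In particular, $u$ is strictly hyperbolic away from the origin.

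### 2.2. The iteration and the proof of Theorem 2

We seek other solutions of the form $u+w$, where $w=\partial_x\phi$ and
$$
\partial_t\phi+A(u)\partial_x\phi=-Q,\qquad Q:=f(u+w)-f(u)-A(u)w.\tag{2.4}
$$
Our perturbations will satisfy
$$
\operatorname{supp}\phi(t)\subset\{|x|\le2\bar ct/3\},\qquad\|w(t)\|_{C^2}\le a(t)^{10}.\tag{2.5}
$$

For $\psi\in\mathbb R^d$, put
$$
|\psi|_\gamma^2=\psi_1^2+\gamma^{-1}\psi_2^2+\gamma^{-1/2}\sum_{j\ge3}\psi_j^2,
$$
and let $|\cdot|_*$ be the dual norm. A matrix $B$ has operator norm at most $C\gamma^{-1/2}|B|$ in either norm. We denote the corresponding $L^2_x$ norms by $\|\cdot\|_\gamma$ and $\|\cdot\|_*$, and set
$$
E_m(t)=\|\partial_x^m\phi(t)\|_\gamma.
$$

The parameters of the $k$th stage are
$$
\delta=10^{-3},\quad\Lambda_k=a_k^{-1/2-\delta},\quad\tau_k=t_k^{6/5},\quad T_k=t_k^{9/10},\quad\varepsilon_k=a_k^{N_k},
$$
and an even integer $s_k$. The sequences $s_k$ and $N_k$ tend to infinity slowly, as specified in Appendix C. For large $k$, we define $n_k$ by
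$$
\varepsilon_k\le2^{n_k}\Lambda_k^{5/2}\varepsilon_{k+1}^2<2\varepsilon_k,\tag{2.6}
$$
and we set the remaining $n_k$ equal to zero. This fixes $u$. Low frequencies are measured by
$$
\|\psi\|_{-j,k}=\|(1-\Lambda_k^{-2}\partial_x^2)^{-j/2}\psi\|_{L^2}.
$$

Let $K\ge k$ and $M>0$. A smooth solution $\phi$ of (2.4)–(2.5) on $[\tau_K,\tau_k]$ is *of type $(k,M)$* if it has the following three properties. First, with a fixed sequence of constants $C_m$,
$$
\begin{aligned}
E_m(\tau_K)&\le C_ma_{K+1}^{-m-2}\varepsilon_{K+1}^2&&(m\ge0),\\
E_0(t)&\le\varepsilon_j/a_j&&(\tau_j\le t\le\tau_{j-1},\ k<j\le K).
\end{aligned}\tag{2.7}
$$
Second,
$$
E_0(\tau_k)^2+E_1(\tau_k)^2\le a_k^{10}M.\tag{2.8}
$$
Third, for some $\bar t\in[0,\tau_k]$, the distribution
$$
\zeta=\phi(\tau_k)-M\big((\tau_k-\bar t)\delta_0'\,e_1-\delta_0\,e_2\big)
$$
satisfies
$$
\|\zeta_1\|_{-s_k,k}+a(\tau_k)^{-1/2}\|\zeta_2\|_{-s_k,k}+a(\tau_k)^{-1/4}\sum_{j\ge3}\|\zeta_j\|_{-s_k,k}\le a_k^{0.11}\Lambda_k^{3/2}M.\tag{2.9}
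$$
This last property says that, at frequencies up to $\Lambda_k$, the perturbation is the response to a point source of strength $M$.

**Proposition 4** (Iterative proposition). *There is $k_0$ such that the following holds for $K\ge k>k_0$. Suppose that $\phi$ is of type $(k,M)$, and that*
$$
Z:=2^{n_k}\Lambda_k^{5/2}M\in I_k:=[a_k\varepsilon_k,\ \varepsilon_k/a_k].
$$
*Then $\phi$ extends to time $\tau_{k-1}$ and is of type $(k-1,M')$, where*
$$
M'=\int_{\tau_k}^{T_k}\!\!\int w_1^2\,dx\,dt,\qquad a_kZ^2\le M'\le Z^2/a_k.\tag{2.10}
$$

We postpone the proof to Section 3.

*Proof of Theorem 2.* Fix an even $\chi\in C_c^\infty(-1,1)$ with integral one, whose moments of orders $1,\dots,99$ vanish. Write $\chi_h=h^{-1}\chi(\cdot/h)$. For large $K$, prescribe
$$
\phi(\tau_K)=M(\tau_K\chi_h'\,e_1-\chi_h\,e_2),\qquad h=a_{K+1},
$$
where $Z_K=2^{n_K}\Lambda_K^{5/2}M$ ranges over $I_K$. Then $M\le\varepsilon_{K+1}^2/a_K$ and $E_m(\tau_K)\le C_ma_K^{-1}h^{-m-3/2}M$, which give (2.7) and (2.8). With $\bar t=0$, we have $\|\zeta\|_{-3,K}\le Ch\Lambda_K^{5/2}M$, which gives (2.9). So $\phi$ is of type $(K,M)$.

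Suppose that, on a compact interval of starting parameters, the solutions are of type $(k,M_k)$. Suppose also that $Z_k=2^{n_k}\Lambda_k^{5/2}M_k$ maps this interval continuously onto $I_k$. Proposition 4 defines $M_{k-1}$ and $Z_{k-1}$, again continuously. By (2.6) and (2.10),
$$
\begin{aligned}
Z_k=a_k\varepsilon_k&\ \Longrightarrow\ Z_{k-1}\le2a_k\varepsilon_{k-1}<\min I_{k-1},\\
Z_k=\varepsilon_k/a_k&\ \Longrightarrow\ Z_{k-1}\ge\varepsilon_{k-1}/a_k>\max I_{k-1}.
\end{aligned}
$$
Hence $Z_{k-1}$ maps some compact subinterval onto $I_{k-1}$. By downward induction, for each $z\in I_{k_0}$ there is a solution $\phi^{K,z}$ on $[\tau_K,\tau_{k_0}]$ of type $(k_0,M_{k_0})$ with $Z_{k_0}=z$.

The energy estimate (3.4) below, together with (2.7), gives for every $m$
$$
E_m(t)\le\sup_{j\ge k}a_j^{N_j-C_m},\qquad\tau_k\le t\le\tau_{k-1},
$$
uniformly in $K$. Since $N_j\to\infty$, every spatial derivative of $\phi^{K,z}$ is $O(a(t)^\nu)$ for every $\nu$, uniformly in $K$. The equation gives the same for time derivatives.

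A subsequence therefore converges, with all derivatives on compact subsets of $\{t>0\}$, to a solution $\phi^z$ of (2.4)–(2.5). The limit vanishes to infinite order at $t=0$. Thus $u+\partial_x\phi^z$ is a smooth solution with the same data as $u$, and it is strictly hyperbolic away from the origin.

The integral in (2.10) with $k=k_0+1$ passes to the limit and determines $z$, so these solutions are distinct. If two of them agreed near the origin, they would agree at some small positive time, and then at all times by classical uniqueness.

It remains to extend the solutions to $x\in\mathbb R$. Let $\psi$ be smooth and nondecreasing, with $\psi(x)=x$ on $[-1,1]$ and $\psi'=0$ outside $[-2,2]$. For small $x_0$, put
$$
U_0(x)=U^1\big(0,x_0\psi(x/x_0)\big).
$$
Since $U^1$ vanishes to infinite order at the origin, $U_0\to0$ in $C^m$ as $x_0\to0$. The data are uniformly strictly hyperbolic on $|x|\ge x_0/4$, so they have a unique solution on $|x|\ge x_0/4+\bar ct$ for a short time. On the overlap with $|x|\le x_0-\bar ct$, it agrees with each of our local solutions. Gluing completes the proof. $\square$

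## 3. Proof of Proposition 4

### 3.1. Energy estimates

Our first estimate gives the exact growth that a pump can cause. Define
$$
\sigma=\max(r_+,\rho/20),\qquad\Theta=-\frac12\int_\sigma^\infty(p')_-\,dr.
$$
Then $\Theta\le0$ is locally Lipschitz, and $|\nabla\Theta|\le\rho^{-C}$. It increases by $\log2$ as $\sigma$ crosses one period of a pump. We call a $C^1$ matrix field $B$ *admissible* if
$$
|B-A(U^1)|+|\nabla(B-A(U^1))|\le a(\rho)^{3/2}.
$$

**Lemma 5.** *Let $B$ be admissible, and let $\partial_t\psi+B\partial_x\psi=h$ in $\{\rho\le\rho_0\}$ between the times $0<t'<t$. With norms taken over the sections of this region,*
$$
\|e^{-\Theta}\psi(t)\|_\gamma\le C\|e^{-\Theta}\psi(t')\|_\gamma+C\int_{t'}^t\|e^{-\Theta}h\|_\gamma.\tag{3.1}
$$

*Proof.* Use (2.1), and note that $\alpha=\gamma+O(a(\rho)^{3/2})$ in $C^1$. For $c\in[c_4,c_3]$, put $\partial_c=\partial_t+c\partial_x$. This derivative is nonnegative on $r_+$, $r_-$ and $\rho$. We claim that
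$$
\partial_c\Theta\ge0,\qquad-\frac{\partial_c\alpha}{\alpha}\le2\partial_c\Theta+C.\tag{3.2}
$$
The first inequality is clear. Since $a$ and $G$ are increasing,
$$
-\frac{\partial_c\alpha}\alpha\le(p')_-(r_+)\frac{F(r_+)}{\alpha}\,\partial_cr_++C.
$$
Where $r_+\ge\rho/20$, the claim follows from $F/\alpha\le1+a(\rho)^{1/3}$. Where $r_+<\rho/20$, the first term on the right is at most
$$
C\rho^{-4}\frac{a(\rho/20)}{a(\rho/2)}\le C\rho^{2\log10-4}\le C.
$$

Now put $y=P^{-1}\psi$ and $\Sigma=\operatorname{diag}(1,\alpha^{-1},\alpha^{-1/2},\dots,\alpha^{-1/2})$. The quadratic form $y\cdot\Sigma y$ is uniformly equivalent to $|\psi|_\gamma^2$, and $\Sigma D$ is symmetric. Moreover,
$$
\partial_ty+D\partial_xy=P^{-1}h+O(|\nabla B|)y.
$$
The last matrix is bounded in the $\Sigma$ norm, since $\alpha^{-1/2}|\nabla B|\le C$. It therefore suffices to check that
$$
\partial_t(e^{-2\Theta}\Sigma)+\partial_x(e^{-2\Theta}\Sigma D)\le Ce^{-2\Theta}\Sigma.
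$$

The first block of $\Sigma D$ is $\begin{pmatrix}b&1\\1&b/\alpha\end{pmatrix}$. The $x$ derivative contributes at most $\rho^{-C}a(\rho)^{1/2}e^{-2\Theta}\Sigma$ to this block, and the $t$ derivative is controlled by (3.2) with $c=0$. For the entry $j\ge3$, use (3.2) with $c=c_j$; replacing $c_j(B)$ by $c_j$ causes a bounded error. Finally, the lateral boundary terms have the good sign, because all speeds are smaller than $\bar c$. $\square$

The second estimate shows that the pumps do not amplify frequencies much larger than $a(t)^{-1/2}$. This protects the packets left over from earlier stages.

**Lemma 6.** *Let $\phi$ satisfy (2.4)–(2.5) on $[t',t]$. For $m\ge1$,*
$$
a(t)^{1/4}E_m(t)\le(t')^{-C_m}a(t')^{1/4}E_m(t')+\sup_{t'\le\tilde t\le t}\tilde t^{-C_m}a(\tilde t)^{-1/4}\sum_{j<m}E_j(\tilde t).\tag{3.3}
$$
*For $m=1$, this also holds with the weight $e^{-\Theta/2}$ inside all the norms.*

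*Proof.* Apply (2.1) to $B=A(u+w)$. In the cone, $\alpha\ge t^Ca(t)$ and $|\nabla^j\alpha|\le t^{-C}a(t)$ for $j\le2$. For $y=P^{-1}\psi$, define $z=L\psi$ by
$$
z_{1,2}=2^{-1/2}(\alpha^{1/4}y_1\pm\alpha^{-1/4}y_2),\qquad z_j=y_j\quad(j\ge3).
$$
Let $\omega=1$, or $\omega=e^{-\Theta}$ in the weighted case. Put
$$
z^m=L\partial_x^m\phi,\qquad X_m=\|\omega^{1/2}z^m\|_{L^2},\qquad Y_m=\sum_{j\le m}X_j.
$$
Up to factors $t^{\pm C}$, $X_m$ equals $a(t)^{1/4}E_m$, or its weighted version.

Write $(\partial_t+B\partial_x)\partial_x^m\phi=h_m$. Then $h_0=O(|w|^2)$, and for $m\ge1$,
$$
h_m=-[\partial_x^{m-1},B]\partial_xw-\partial_x^{m-1}\big((B-A(u))\partial_xu\big).
$$
In the Leibniz expansion, a term with only one factor involving $w$ also contains a derivative of $u\in S^1$. Terms with several such factors are bounded in $L^2$ by $C_m\|w\|_{C^1}\|w\|_{H^{m-1}}$, by the Gagliardo–Nirenberg inequality. Hence
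$$
\|\omega^{1/2}Lh_0\|_{L^2}\le a(t)^9X_1,\qquad\|\omega^{1/2}Lh_m\|_{L^2}\le t^{-C_m}a(t)^{1/2}Y_m.
$$
For $m\le1$ these bounds are pointwise, so the weight is allowed.

Let $\mathcal D_i$ denote differentiation along the $i$th characteristic of $B$. Thus $\mathcal D_1-\mathcal D_2=2\sqrt\alpha\,\partial_x$. With $g=\partial_t\alpha/(4\alpha)$, direct computation gives
$$
\mathcal D_1z_1^m=gz_2^m+\dots,\qquad\mathcal D_2z_2^m=gz_1^m+\dots,\qquad\mathcal D_jz_j^m=\dots\quad(j\ge3),
$$
where the omitted terms are $O(|z^m|+|Lh_m|)$. By (3.2), $\mathcal D_i\omega\le C\omega$. Consequently,
$$
\frac12\frac d{dt}X_m^2\le2\int\omega g\,z_1^mz_2^m\,dx+C_mX_mY_m.
$$

To remove the integral, introduce
$$
\mathcal I=\int\omega g\,\alpha^{-1/2}z_1^mz_2^{m-1}\,dx,\qquad|\mathcal I|\le t^{-C}a(t)^{-1/2}X_mX_{m-1}.
$$
Differentiate the integrand along $\mathcal D_1$. Since $\partial_xz^{m-1}=z^m+O(t^{-C}|z^{m-1}|)$, we have
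$$
\mathcal D_1z_2^{m-1}=2\sqrt\alpha\,z_2^m+O\big(t^{-C}|z^{m-1}|+|Lh_{m-1}|\big).
$$
The first term reproduces the unwanted integral. In the other terms, derivatives of $\omega g\alpha^{-1/2}$ cost only powers of $t^{-1}$. Young's inequality gives
$$
\frac d{dt}\Big(\frac12X_m^2-\mathcal I\Big)\le C_mX_m^2+t^{-C_m}a(t)^{-1}Y_{m-1}^2.
$$
The bound on $\mathcal I$ and Gronwall's inequality now yield (3.3). $\square$

Since $a$ is increasing, induction on $m$ in (3.3) gives
$$
E_m(t)\le(t')^{-C_m}a(t')^{-m/2}\sum_{j\le m}E_j(t')+\sup_{t'\le\tilde t\le t}\tilde t^{-C_m}a(\tilde t)^{-m/2}E_0(\tilde t).\tag{3.4}
$$

### 3.2. The resonant model

From now on, $\phi$, $M$ and $Z$ are as in Proposition 4. We drop the index $k$ from $\Lambda,\tau,T,\theta,n,s$ and from $\|\cdot\|_{-j,k}$. We write
$$
X\lesssim Y\quad\text{if}\quad X\le a_k^{-o(1)}Y\quad\text{as }k\to\infty,
$$
uniformly in all other quantities. This notation absorbs $t^{-C}$ and $t^{-C_s}$ for $t\ge\tau_{k+1}$; see Appendix C.

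Put $W=\exp(\Theta-\Theta(\tau,0))$ and $t^\pm=C_1^{\pm1}t_k$, where $C_1=40+\bar c/c_3$. On $\{t\ge\tau,\ \rho\le3\tau_{k-1}\}$, the range of $\sigma$ meets only the $k$th pump. Hence $1\le W\le2^n$ there. In the cone,
$$
W=1\quad(\tau\le t\le t^-),\qquad W=2^n\quad(t^+\le t\le\tau_{k-1}).\tag{3.5}
$$

Let $J$ be convolution with $\chi_{1/\Lambda}$, and let $\ell=a_k^{0.4}\ge\Lambda^{-1}$. In the region above, $W$ and $\gamma$ change by at most a bounded factor over distances $O(\ell)$. Write $W_0(t)=W(t,0)$ and $\gamma_0(t)=\gamma(t,0)$.

We compare $\phi$ with the distribution $\Phi=(\Phi_1,\Phi_2,0,\dots,0)$ defined by
$$
\partial_t\Phi_1+\partial_x\Phi_2=0,\qquad\partial_t\Phi_2+\gamma_0(t)\partial_x\Phi_1=0,\qquad\Phi(\tau)=\phi(\tau)-\zeta.
$$

**Lemma 7.** *For $\tau\le t\le T$, the distribution $\Phi(t)$ is supported in $|x|\le\ell$, and*
$$
\|\Phi_1\|_{-2}\le CW_0\Lambda^{3/2}M,\qquad\|\Phi_2\|_{-2}\le CW_0\Lambda^{1/2}\big(1+a(t)^{1/2}\Lambda\big)M.\tag{3.6}
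$$
*Moreover,*
$$
\int_{t^-}^{t^+}\|\partial_xJ\Phi_1\|_{L^2}^2\,dt\gtrsim a_k^{5\delta}Z^2.\tag{3.7}
$$

*Proof.* The support property follows from $\int_\tau^T\sqrt{\gamma_0}\,dt\le a(T)^{1/2}\le\ell$. Write $\widehat\Phi_1=iMy_1$ and $\widehat\Phi_2=-My_2$. Then
$$
\dot y_1=\xi y_2,\qquad\dot y_2=-\xi\gamma_0y_1,\qquad y(\tau)=\big(\xi(\tau-\bar t),1\big).
$$
Until the first time at which $\gamma_0\xi^2\ge1$, the pair $(y_1/\xi,y_2)$ solves a system with bounded coefficients, and so is bounded. From then on we use that $W_0^{-2}(y_1^2+y_2^2/\gamma_0)$ is nonincreasing, because $-\dot\gamma_0/\gamma_0\le(p')_-$. Thus
$$
|y_1|\le CW_0|\xi|,\qquad|y_2|\le CW_0(1+\sqrt{\gamma_0}\,|\xi|),
$$
and (3.6) follows from Plancherel's theorem.

For (3.7), let $\lambda=\pi/(4\theta\sqrt{a_k})$, and consider the band $\lambda\le\xi\le\lambda(1+t_k^{1/2})$. Put $Y=y_2/\sqrt{a_k}$. At time $t_k$, write $(y_1,Y)=R(\sin\vartheta,\cos\vartheta)$.

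*The state before the pump.* On $[\tau,t_k]$ we have $0\le\dot\gamma_0/\gamma_0\le C|\log t|/t$. Hence $H=y_2^2+\gamma_0y_1^2$ is nondecreasing, is at least $1$, and satisfies $\dot H/H\le C|\log t|/t$. Since $a_kR^2$ is comparable to $H(t_k)$, we get $R\gtrsim\lambda$. Furthermore,
$$
\frac d{dt}(y_2\partial_\xi y_1-y_1\partial_\xi y_2)=H,
$$
so that
$$
\partial_\xi\vartheta=\frac{\tau-\bar t+\int_\tau^{t_k}H\,dt}{\sqrt{a_k}\,R^2},\qquad\frac{\sqrt{a_k}\,t_k}{C|\log t_k|}\le\partial_\xi\vartheta\le C\sqrt{a_k}\,t_k.
$$
Across the band, $\vartheta$ therefore increases by at least $t_k^{-1/2}/(C|\log t_k|)>2\pi$. It follows that $|y_1(t_k)|\ge R/\sqrt2$ on a subset $\Xi$ of the band with $|\Xi|\gtrsim\lambda$.

*The action of the pump.* Suppose first that $\xi=\lambda$, and that $\gamma_0$ equals $4a_k$ for a time $\theta$ and then $a_k$ for a time $2\theta$. The two phases act by
$$
(y_1,Y)\mapsto(Y/2,-2y_1)\mapsto(-2y_1,-Y/2).
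$$
The actual function $\gamma_0/a_k$ differs from this step function by $O(t_k^{1/2})$ in mean over each period. Indeed, the transitions occupy a fraction $O(\theta)$ of the period, $G(t)\le ta(t)$, and $a(t)/a_k=1+O(t_k^{3/4}|\log t_k|)$ during the pump. So, throughout the band, each period has transfer matrix
$$
\operatorname{diag}(-2,-1/2)+O(t_k^{1/2}).
$$

Since $nt_k^{1/2}\le t_k^{1/4}$, at the end of the pump we have $|y_1|\ge2^nR/2$ and $|y_1|+|Y|\le C2^nR$ for $\xi\in\Xi$. The bound $|y_1|\ge2^nR/4$ then persists for a time $\theta/C$. Also $\widehat\chi(\xi/\Lambda)\ge1/2$ on the band. The left side of (3.7) is thus
$$
\gtrsim4^n\lambda^5M^2=(\lambda/\Lambda)^5Z^2\ge a_k^{5\delta}Z^2.\qquad\square
$$

### 3.3. Comparison at low frequencies

**Lemma 8.** *Let $t^-\le t\le T$. Suppose that $\phi$ exists and satisfies (2.5) up to time $t$, and that*
$$
\int_\tau^t\|W^{-1/2}w\|_{L^2}^2\le a_k^2M.\tag{3.8}
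$$
*Then, for $i=0,1$,*
$$
\|W^{-1}\partial_x^iJ(\phi-\Phi)(t)\|_\gamma\lesssim a_k^{1/10}\Lambda^{i+3/2}M.\tag{3.9}
$$

*Proof.* Let $g$ be supported in the section of the cone at time $t$, with $\|Wg\|_*\le1$. Solve backwards
$$
\partial_t\eta+\partial_x(A(u)^{\mathsf T}\eta)=0,\qquad\eta(t)=\Lambda^{-i}\partial_x^iJg.
$$
The solution is supported in $\rho\le3T$. By duality, (3.1) gives the corresponding backward estimate for this equation in the norm $\|W\cdot\|_*$.

Differentiating up to $s$ times produces commutators whose coefficients are bounded by $\rho^{-C_s}a(\rho)$. Their operator norms for $|\cdot|_*$ are $\lesssim a(T)^{1/2}$. Gronwall's inequality therefore gives
$$
\sum_{j\le s}\Lambda^{-j}\|W\partial_x^j\eta(t')\|_*\lesssim1,\qquad\tau\le t'\le t.\tag{3.10}
$$

Let $\mathcal R=A(u)-A_0-\gamma_0\,e_2\otimes e_1$. Then
$$
\langle\phi-\Phi,\eta\rangle(t)=\langle\zeta,\eta(\tau)\rangle-\int_\tau^t\langle Q,\eta\rangle-\int_\tau^t\langle\mathcal R\partial_x\Phi,\eta\rangle.
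$$
We bound the three terms in turn.

*Initial error.* We have $W\ge1$ and $\gamma\gtrsim a(\tau)$ on the support of $\eta$. So (2.9) and (3.10) give $|\langle\zeta,\eta(\tau)\rangle|\lesssim a_k^{0.11}\Lambda^{3/2}M$.

*Quadratic error.* By (3.10) and Sobolev's inequality,
$$
\|W\eta\|_{L^\infty}\lesssim a(\tau)^{-1/2}\Lambda^{1/2}\le a_k^{-1}.
$$
Since $|Q|\le C|w|^2$, assumption (3.8) shows that the second term is $\lesssim a_kM$.

*Model error.* Only the region $|x|\le2\ell$ matters. There, for $j\le3$,
$$
\Lambda^{-j}|\partial_x^j\mathcal R|\lesssim a(t'),\qquad\Lambda^{-j}|\partial_x^j\mathcal R_{21}|\lesssim\ell\,a(t').
$$
The second bound uses $A_{21}(u)-\gamma\in S^2$ and $\max(a(t'),\Lambda^{-1})\le\ell$. In the same region, (3.10) bounds the scaled $H^3$ norms of $W_0\eta_1$, $W_0\eta_2$ and $W_0\eta_j$ ($j\ge3$). The bounds are $\lesssim1$, $\lesssim a(t')^{-1/2}$ and $\lesssim a(t')^{-1/4}$, respectively. Inserting a cutoff at scale $\ell$ and using (3.6), we find
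$$
\begin{aligned}
|\langle\mathcal R\partial_x\Phi,\eta\rangle|
&\lesssim\Lambda^{5/2}M\Big(a(t')^{3/4}+\ell\,a(t')^{1/2}+\Lambda^{-1}a(t')^{1/2}+a(t')\Big)\\
&\lesssim a(T)^{3/4}\Lambda^{5/2}M\le a_k^{1/10}\Lambda^{3/2}M.
\end{aligned}
$$
Taking the supremum over $g$ proves (3.9). $\square$

### 3.4. Amplification

We extend $\phi$ to time $\tau_{k-1}$ by a continuity argument. As long as (2.5) holds, (3.4) and (2.7) give, for each fixed $m$,
$$
E_m(t)\lesssim\varepsilon_{k+1}^{1/2}+\sup_{\tau\le\tilde t\le t}a(\tilde t)^{-m/2}E_0(\tilde t).\tag{3.11}
$$
If $E_0\le\varepsilon_k/a_k$ on $[\tau,t]$, then the cases $m\le4$ give $\|w\|_{C^2}\le a_k^{-5}\varepsilon_k$. This improves the bound in (2.5), and the support condition follows from finite speed of propagation. So $u+w$ stays strictly hyperbolic and can be continued. It is therefore enough to prove a priori estimates which improve $E_0\le\varepsilon_k/a_k$.

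We will use that $\partial_t\phi+B\partial_x\phi=0$ for the admissible field $B=\int_0^1A(u+qw)\,dq$.

**Before the pump.** On $[\tau,t^-]$, Lemma 5 and (3.5) give $E_0(t)\le CE_0(\tau)$. By (3.3) and (2.8),
$$
E_0(t)^2+E_1(t)^2\le a_k^8M.\tag{3.12}
$$

**During the pump.** On $[t^-,t^+]$ we have $a_k\lesssim a(t)\lesssim a_k$. We add (3.8) to the continuity assumptions. By (3.6) and (3.9),
$$
\|W^{-1}J\phi\|_\gamma\lesssim\Lambda^{3/2}M.
$$
For $\beta\in\{0,1/2\}$, let $E_m^\beta=\|W^{-\beta}\partial_x^m\phi\|_\gamma$. Splitting $\phi=J\phi+(\phi-J\phi)$, we get
$$
E_0^\beta\lesssim2^{(1-\beta)n}\Lambda^{3/2}M+\Lambda^{-1}E_1^\beta.
$$
Insert this in Lemma 6, and use $a_k^{-1/2}=a_k^\delta\Lambda$. With suprema over $[t^-,t]$,
$$
\sup E_1^\beta\lesssim a_k^4M^{1/2}+2^{(1-\beta)n}\Lambda^{5/2}M+a_k^\delta\sup E_1^\beta.
$$
The last term can be absorbed. For $\beta=1/2$, the result is
$$
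\|W^{-1/2}w\|_{L^2}^2\lesssim(a_k^8+Z\Lambda^{5/2})M\lesssim a_k^8M.
$$
Together with (3.12), this improves (3.8). For $\beta=0$, we obtain $E_1\lesssim Z$ and $E_0\lesssim Z/\Lambda$.

**After the pump.** On $[t^+,\tau_{k-1}]$, Lemma 5 and (3.5) give $E_0(t)\le CE_0(t^+)$. Using (3.3) once more, we conclude that
$$
E_0(t)\lesssim Z/\Lambda,\qquad E_1(t)\lesssim\big(a_k/a(t)\big)^{1/4}Z,\qquad t^-\le t\le\tau_{k-1}.\tag{3.13}
$$
This closes the continuity argument and proves (2.7) with $k-1$ in place of $k$.

On $[t^+,T]$ we have $\|W^{-1/2}w\|_{L^2}^2\lesssim2^{-n}Z^2=Z\Lambda^{5/2}M$. Thus (3.8), and hence (3.9), hold up to time $T$. By (3.11)–(3.13), $E_{101}\lesssim a_k^{-101/2}Z/\Lambda$. The vanishing moments of $\chi$ then give
$$
\|w-Jw\|_\gamma\le C\Lambda^{-100}E_{101}\lesssim a_k^{101\delta}Z.
$$
Combining this with (3.9), we arrive at
$$
\|w-\partial_xJ\Phi\|_\gamma\lesssim a_k^{1/10}Z,\qquad t^-\le t\le T.\tag{3.14}
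$$

### 3.5. The new source

#### 3.5.1. Size and concentration

Define $M'$ by the integral in (2.10). From (3.7) and (3.12)–(3.14),
$$
a_k^{6\delta}Z^2\le M'\lesssim Z^2.\tag{3.15}
$$
This proves the bounds in (2.10). Also, (3.13) gives
$$
E_0(\tau_{k-1})^2+E_1(\tau_{k-1})^2\le a_k^{0.4}Z^2\le a_{k-1}^{10}M',
$$
which is (2.8) at the next stage. It remains to prove (2.9).

Write $w^\sharp=(w_2,\dots,w_d)$. By (2.2),
$$
Q_2=w_1^2+O\big(|w||w^\sharp|+(|u|+|w|)|w|^2\big).
$$
Let $q=\mathbf 1_{[\tau,T]}(t)\,w_1^2$, so that $\iint q=M'$. With time integrals over $[\tau,\tau_{k-1}]$, we claim that
$$
\iint|Q_2-q|+\iint\big||w|^2-q\big|+\iint_{|x|>2\ell}q\le a_{k-1}^{32}M'.\tag{3.16}
$$

The interval $[\tau,t^-]$ contributes at most $M\le a_kZ^2$, by (3.12). The interval $[T,\tau_{k-1}]$ contributes $\lesssim a_k^{0.095}Z^2$, by (3.13). On $[t^-,T]$, we have
$$
\|w^\sharp\|_{L^2}\lesssim a(T)^{1/4}Z,\qquad|u|+|w|\lesssim a(T),\qquad\|w\|_{L^2(|x|>2\ell)}\lesssim a_k^{1/10}Z.
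$$
The last bound follows from (3.14) and the support of $\Phi$. So the left side of (3.16) is $\lesssim a_k^{0.095}Z^2$. By (3.15), it is at most $a_k^{0.08}M'=a_{k-1}^{32}M'$, as claimed. In particular, $\iint|Q|\le CM'$.

#### 3.5.2. The low-frequency bound

For the rest of the proof, $\lesssim$ and $\|\cdot\|_{-j}$ refer to stage $k-1$. We write $\Lambda',\tau',s'$ for $\Lambda_{k-1},\tau_{k-1},s_{k-1}$.

Let $\widetilde A$ be $A(u)-A_0$ multiplied by a smooth function of $x/t$, which is supported in the cone and equals one for $|x|\le2\bar ct/3$. Then $|\partial_x^j\widetilde A|\lesssim a(\tau')$ for $j\le s'$ and $t\in[\tau,\tau']$. Duhamel's formula reads
$$
\phi(t)=S(t-\tau)\phi(\tau)-\int_\tau^tS(t-\tilde t)\big(\widetilde A\partial_x\phi+Q\big)\,d\tilde t,\tag{3.17}
$$
where
$$
S(t)\psi=\big(\psi_1-t\partial_x\psi_2,\ \psi_2,\ \psi_3(\cdot-c_3t),\dots,\psi_d(\cdot-c_dt)\big).
$$
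We have $\|S(t)\psi\|_{-j}\le C\Lambda'\|\psi\|_{-j+1}$ and $\|Q\|_{-1}\le C(\Lambda')^{1/2}\|Q\|_{L^1}$. By (2.8) and (C.2), $\|\phi(\tau)\|_{L^2}\le M^{1/2}\le a_kM'$.

Put $D_j=\sup_{[\tau,\tau']}\|\phi\|_{-j}$. Since $a(\tau')(\Lambda')^2=a_{k-1}^{0.438}$, formula (3.17) gives
$$
D_j\le C(\Lambda')^{3/2}M'+a_{k-1}^{0.4}D_{j-2},\qquad2\le j\le s'.
$$
We iterate from $D_0\le1$. Because $s'\ge10^4N_k$ and $M'\ge a_k^{2N_k+3}$, the result is
$$
D_{s'-2}\le C(\Lambda')^{3/2}M'+a_{k-1}^{0.2(s'-2)}\le C(\Lambda')^{3/2}M'.\tag{3.18}
$$

#### 3.5.3. The leading term

Take $t=\tau'$ in (3.17). We measure each term in the norm on the left of (2.9), at stage $k-1$, and divide by $(\Lambda')^{3/2}M'$.

The initial term contributes at most $a_{k-1}$. By (3.18) and the formula for $S$, the term $\widetilde A\partial_x\phi$ contributes
$$
\lesssim a(\tau')(\Lambda')^2+a(\tau')^{1/2}\Lambda'\lesssim a_{k-1}^{0.219}.
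$$
The components $Q_j$ with $j\ne2$ contribute
$$
\lesssim a(\tau')^{-1/4}(\Lambda')^{-1}=a_{k-1}^{0.141}.
$$

Finally, replace $Q_2(t)$ by $\big(\int q(t,x)\,dx\big)\delta_0$. By (3.16) and the bound $\|\delta_x-\delta_0\|_{-2}\le C(\Lambda')^{3/2}|x|$, the error has time-integrated $\|\cdot\|_{-2}$ norm at most
$$
C(\Lambda')^{1/2}\big(a_{k-1}^{32}+\ell\Lambda'\big)M'.
$$
Since $\ell=a_{k-1}^{160}$, this error contributes at most $a_{k-1}$.

The sum of these errors is less than $a_{k-1}^{0.11}$. The remaining term in (3.17) is exactly
$$
M'\big((\tau'-\bar t')\delta_0'\,e_1-\delta_0\,e_2\big),\qquad\bar t'=\frac1{M'}\iint t\,q\,dx\,dt\in[0,\tau'].
$$
This proves (2.9) at stage $k-1$, and with it Proposition 4. $\square$

## Appendix A. Proof of Theorem 1

By Theorem 2, it suffices to verify (A1) and (A2). The characteristic polynomial of (1.1) is
$$
\mathcal P(c;U)=\big((c-v_1)^2-h_1\big)\big((c-v_2)^2-h_2\big)-\mu h_1h_2.
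$$
Since $(1-V^2)^2=\mu$,
$$
\mathcal P(c;U_*)=c^2\big(c^2-2(1+V^2)\big).
$$
For each root $c$, the eigenspace is spanned by
$$
\Big(1,\ (c-V)^2-1,\ c-V,\ (c+V)\big((c-V)^2-1\big)\Big).
$$
This proves (A1).

Near $U_*$ we have $\mathcal P(0;U)=(b^2-\alpha)c_3(U)c_4(U)$. Differentiating at $U_*$ gives
$$
2(1+V^2)\,d\alpha=\sqrt\mu\,V\,\big[V(dh_1+dh_2)-2(dv_1-dv_2)\big].
$$
On the eigenvector above, the bracket equals
$$
2c^3-Vc^2-4(1+V^2)c+3V^3.
$$
This is $3V^3$ when $c=0$, and $V(V^2-2)$ when $c^2=2(1+V^2)$. Neither vanishes, because $0<V<1$. This proves (A2). $\square$

## Appendix B. Proof of Proposition 3

The only result from Section 3 used here is Lemma 5, which does not involve $u$.

**An approximate solution.** If $g\in S^\nu$, then the solution of $(\partial_t+A_0\partial_x)v=g$ with $v(0)=0$ also belongs to $S^\nu$. Indeed, it is obtained by integrating $g$ and $\partial_xg_2$ along lines on which $\rho$ increases.

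Write $\mathcal E(U)=\partial_tU+\partial_xf(U)$, so that $\mathcal E(U^1)\in S^2$. Define $U^{m+1}=U^m+v^{m+1}$ by
$$
(\partial_t+A_0\partial_x)v^{m+1}=-\mathcal E(U^m),\qquad v^{m+1}(0)=0.
$$
Then $\mathcal E(U^{m+1})=\partial_x\big(f(U^{m+1})-f(U^m)-A_0v^{m+1}\big)$. By induction, $v^m\in S^m$ and $\mathcal E(U^m)\in S^{m+1}$.

We sum these corrections by Borel's method. Let $\kappa$ be a smooth cutoff on $\mathbb R^2$ which equals one near the origin. Choose $\rho_m\downarrow0$ so fast that all derivatives of $\kappa(t/\rho_m,x/\rho_m)v^m$ of order at most $m$ are bounded by $2^{-m}a(\rho)^{m-1}$. Put
$$
\bar U=U^1+\sum_{m\ge2}\kappa(t/\rho_m,x/\rho_m)\,v^m.
$$
Then $\bar U(0)=U^1(0)$, and $\bar U-U^m\in S^{m+1}$ for every $m$. Hence $\bar{\mathcal E}:=\mathcal E(\bar U)\in S^\infty$. All these bounds are uniform over the sequences with $n_k\le t_k^{-1/4}$.

**The choice of $\nu_k$.** Suppose that $n_k\le\nu_k|\log a_k|$. Since $|\log a_k|$ grows geometrically,
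$$
e^{-\Theta}\le\prod_{t_k\ge\rho/40}2^{n_k}\le a(\rho)^{-C\nu(\rho)},\qquad\nu(\rho):=\max\{\nu_k:t_k\ge\rho/40\}.
$$
The bounds on $\bar{\mathcal E}$ do not depend on $(n_k)$. A diagonal argument therefore gives a sequence $\nu_k\to\infty$ so slow that
$$
e^{-\Theta}|\nabla^j\bar{\mathcal E}|\le C_{j,\nu}\,a(\rho)^\nu\qquad\text{for all }j,\nu.\tag{B.1}
$$

**The exact solution.** For small $t'>0$, solve (1.2) in $\Omega\cap\{t\ge t'\}$ with $u(t')=\bar U(t')$. The difference $v=u-\bar U$ satisfies
$$
\partial_tv+A(u)\partial_xv=-(A(u)-A(\bar U))\partial_x\bar U-\bar{\mathcal E}.
$$
Make the continuity assumption $|\partial_x^jv|\le a(\rho)^{10}$ for $j\le2$. Then $A(u)$ is admissible. For $m\le3$, Leibniz's rule gives
$$
\big|(\partial_t+A(u)\partial_x)\partial_x^mv\big|\le\rho^{-C_m}a(\rho)\sum_{j\le m}|\partial_x^jv|+|\partial_x^m\bar{\mathcal E}|.\tag{B.2}
$$
The coefficient $\rho^{-C_m}a(\rho)$ remains bounded after multiplication by $\gamma^{-1/2}$. Apply Lemma 5 on $\{\rho\le\rho_0\}$, and use Gronwall's inequality, (B.1) and $\Theta\le0$. On each section of that region we obtain
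$$
\|v(t)\|_{H^m}\le C_{m,\nu}\,a(\rho_0)^\nu\qquad\text{for every }\nu.
$$

At a given point, take $\rho_0=\min(2\rho,T_0)$. The section through that point has length at least $\rho/C$. Sobolev's inequality then gives $\partial_x^jv=O(a(\rho)^\nu)$ for all $j<m$ and all $\nu$. For $m=3$ and small $T_0$, this improves the continuity assumption. So $u$ exists throughout $\Omega\cap\{t\ge t'\}$.

For $m\ge4$, inequality (B.2) requires pointwise bounds only on derivatives of order at most $\max(2,m-2)$. Induction therefore gives the same estimates for every $m$, and the equation controls the time derivatives. All the bounds are uniform in $t'$. Letting $t'\downarrow0$ along a subsequence, we obtain a solution with $u-\bar U\in S^\infty$ and $u(0)=U^1(0)$. $\square$

## Appendix C. Parameter calculus

The parameters are chosen in the following order. Proposition 3 first provides $\nu_k$, together with bounds on $u$ which do not depend on $(n_k)$.

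The constants $C_s$ in Sections 3.3 and 3.5 depend only on $s$, on these bounds, and on the fixed cutoffs. We next choose even integers $s_k\to\infty$ so slowly that $C_{s_k}\le|\log t_k|^{1/2}$ for large $k$. For $t\ge\tau_{k+1}=t_k^{24}$, it follows that
$$
t^{-C_{s_k}}\le\exp\big(24|\log t_k|^{3/2}\big)=a_k^{-o(1)}.
$$

Finally, we choose a nondecreasing sequence $N_k\to\infty$ such that, for large $k$,
$$
10^4N_{k+1}\le s_k,\qquad1200N_{k+1}\le\nu_k.\tag{C.1}
$$
The integers defined by (2.6) then satisfy
$$
1\le n_k\le1200N_{k+1}|\log a_k|\le\nu_k|\log a_k|\le t_k^{-1/4}
$$
for large $k$, so Proposition 3 applies.

If $Z\in I_k$, then $M\le\varepsilon_{k+1}^2/a_k$. Also $\varepsilon_{k+1}\le\varepsilon_k^{400}$. Hence, for each fixed $C$ and all large $k$,
$$
a_k^{-C}M^{1/2}\le\varepsilon_{k+1}^{1/2}\le a_k^CZ^2,\qquad Z\le a_k^C.\tag{C.2}
$$
These are the inequalities used to discard the contributions of earlier stages.

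The remaining exponents follow from $a(\tau_k)=a_k^{1.44}$, $a(T_k)=a_k^{0.81}$, $a(\tau_{k-1})=a_k^{0.0036}$ and $\Lambda_k=a_k^{-0.501}$:
$$
\Lambda_ka(T_k)^{3/4}=a_k^{0.1065},\qquad\big(a_k/a(T_k)\big)^{1/2}=a_k^{0.095},
$$
$$
a(\tau_k)^{1/2}\Lambda_k=a_k^{0.219},\qquad a(\tau_k)^{-1/4}\Lambda_k^{-1}=a_k^{0.141}.
$$
Each of the finitely many times that Section 3 replaces $\lesssim$ by $\le$, there is a strict gap in the exponent. A single choice of $k_0$ therefore suffices.

## References

[1] M. Adim, R. Bianchini, V. Duchêne, *Relaxing the sharp density stratification and columnar motion assumptions in layered shallow water systems*, arXiv:2405.14164.

[2] R. M. Chen, A. F. Vasseur, C. Yu, *Non-uniqueness for continuous solutions to 1D hyperbolic systems*, arXiv:2407.02927.

[3] M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, arXiv:2503.14699.

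[4] F. Colombini, E. Jannelli, S. Spagnolo, *Nonuniqueness in hyperbolic Cauchy problems*, Ann. of Math. 126 (1987), 495–524.

[5] F. Colombini, S. Spagnolo, *An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$*, Acta Math. 148 (1982), 243–253.

[6] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[7] S. G. Krupa, *The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture*, arXiv:2609.09353.

[8] N. Lerner, T. Nguyen, B. Texier, *The onset of instability in first-order systems*, J. Eur. Math. Soc. 20 (2018); arXiv:1504.04477.

[9] G. Métivier, *Uniqueness and approximation of solutions of first order non linear equations*, Invent. Math. 82 (1985), 263–282.

[10] G. Métivier, *Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems*, Invent. Math. 112 (1993), 217–222.

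[11] G. Métivier, *Remarks on the well-posedness of the nonlinear Cauchy problem*, Contemp. Math. 368 (2005); arXiv:math/0611441.

[12] R. Monjarret, *Local well-posedness of the two-layer shallow water model with free surface*, arXiv:1402.3194.

[13] B. Morisse, *On hyperbolicity and Gevrey well-posedness. Part two: Scalar or degenerate transitions*, arXiv:1611.08184.

[14] K. Ndoumajoud, B. Texier, *On Métivier's Lax–Mizohata theorem and extensions to weak defects of hyperbolicity. Part one*, arXiv:2012.08222.

[15] L. V. Ovsyannikov, *Two-layer "shallow water" model*, J. Appl. Mech. Tech. Phys. 20 (1979), 127–135.

[16] S. Tarama, *Energy estimate for wave equations with coefficients in some Besov type class*, Electron. J. Differential Equations (2007), no. 85.

[17] M. Vishik, *Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I*, arXiv:1805.09426.
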